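# The longest path in the divisor graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(x)$ be the largest number of vertices of a path in the divisor graph on the integers up to $x$. We prove that $f(x)\sim cx/\log x$ for some constant $c$, and that $c>3.07$. Saias conjectured both the asymptotic formula and the inequality $c>3$. We also construct a permutation $(a_n)$ of the positive integers in which one of any two consecutive terms divides the other and $a_n\ll n\log 2n$. This order of growth is optimal. It settles a problem of Erdős, Freud and Hegyvári and proves a conjecture of Tenenbaum in sharp form.

## 1. Introduction

In the *divisor graph*, two distinct positive integers are adjacent if one divides the other. Let $f(x)$ be the largest number of vertices of a simple path in this graph that uses only integers $\le x$. Let $g(x)$ be the same quantity for the larger graph on the integers $\le x$ in which $m,n$ are adjacent if their least common multiple $[m,n]$ is at most $x$.

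**Previous results.** After work of Pollington [Pol], Pomerance [Pom] and Tenenbaum [T], Saias [S1] proved that
$$f(x)\asymp g(x)\asymp x/\log x .$$
In [S2, Conjecture F] he conjectured that $f(x)\sim cx/\log x$ with $3<c<7$. He divided this into three questions: whether $f(x)\log x/x$ converges, whether its lower limit exceeds $3$, and whether its upper limit is less than $7$.

Let $P^-(n)$ be the least prime factor of $n$. The Schinzel–Szekeres function is
$$F(1)=1,\qquad F(n)=\max\{bP^-(b): b\mid n,\ b>1\}\quad(n\ge2).$$
Put $\mathcal A(x)=\{n:F(n)\le x\}$ and $A(x)=|\mathcal A(x)|$. Saias [S2] proved $f(x)\ge A(x/2)$. Weingartner [W] proved $A(x)\sim ax/\log x$ with $a=1.53796\ldots$. Together these give the best previous lower bound, $f(x)>0.76898\,x/\log x$ for large $x$.

The subject began with a related problem of Erdős, Freud and Hegyvári [EFH]: how slowly can $[a_n,a_{n+1}]$ grow for a permutation $(a_n)$ of the positive integers? Their construction was improved by Chen and Ji [CJ]. The best previous bound, $O(n\log^2n)$, is due to Mazet and Saias [MS]. Tenenbaum [T] conjectured that $n(\log n)^{1+o(1)}$ is attainable. Saias [S1] showed that $o(n\log n)$ is not.

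**New results.**

**Theorem 1.** *There are constants $0<c_f\le c_g<\infty$ such that, as $x\to\infty$,*
$$f(x)=c_f\frac{x}{\log x}+O\!\left(\frac{x(\log\log x)^8}{(\log x)^{5/3}}\right),$$
*and the same formula holds for $g(x)$ with $c_g$ in place of $c_f$.*

**Theorem 2.** *For $x\ge15$ we have $f(x)\ge A(2x)$. Consequently $c_f\ge 2a>3.0759$.*

**Theorem 3.** *There is a permutation $(a_n)_{n\ge1}$ of the positive integers such that $a_n\mid a_{n+1}$ or $a_{n+1}\mid a_n$ for every $n$, and*
$$[a_n,a_{n+1}]\ll n\log 2n .$$

Theorems 1 and 2 answer the first two of Saias's questions. We do not determine $c_f$, and we do not decide whether $c_f<7$.

The proof of Theorem 1 has two parts. First, any number of disjoint paths can be joined into one, at negligible cost, if their ends lie in $\mathcal A(x/H)$, where $H$ is a power of $\log x$. Second, after a negligible deletion, every path breaks into such paths, along each of which the large prime factors stay fixed. So $f(x)$ is essentially a sum of independent smaller extremal problems. We do not need to solve these problems. It is enough to know how often each occurs, and Weingartner's estimates tell us that.

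## 2. Notation and quoted results

Let $p_1<p_2<\cdots$ be the primes. Let $P(n)$ be the largest prime factor of $n$, with $P(1)=1$ and $P^-(1)=\infty$. We call $n$ *$y$-smooth* if $P(n)\le y$, and *$y$-rough* if $P^-(n)>y$. The *$y$-rough part* of $n$ is its largest $y$-rough divisor.

A *splitting* of $n$ is a factorization $n=dpe$ with $p$ prime and $P(e)\le p\le P^-(d)$. For $n>1$, $F(n)$ is the maximum of $dp^2$ over all splittings. We use the following immediate properties without comment:

- $n\le F(n)\le nP(n)$;
- $F(m)\le F(n)$ if $m\mid n$;
- $F(rm)=\max(F(r),rF(m))$ if $P(m)\le P^-(r)$.

Besides classical estimates for primes and the upper bound sieve, we need two results.

**Theorem A** (Saias [S2, Proposition 3.1]). *For $x\ge1$, some path in the divisor graph on $[1,2x]$ contains every element of $\mathcal A(x)$.*

Let $A(X,y,z)$ be the number of $z$-rough $n\le X$ with $F(n)\le Xy$.

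**Theorem B** (Weingartner [W, Theorem 10]). *There are numbers $a_{y,z}\asymp \log(1+y/z)/\log 2z$ such that, uniformly for $y,z\ge1$ and $X\ge\max(2,y,z)$,*
$$A(X,y,z)=\frac{a_{y,z}X}{\log Xy}\left(1+O\Big(\frac1{\log Xy}+\frac{\log^2 2yz}{\log^2Xy}\Big)\right)+O(\sqrt{Xy}).$$

We record two consequences. For all $X,y,z\ge1$,
$$A(X,y,z)-1\ll\frac{X\log 2y}{\log (2Xy)\,\log 2z}.\tag{1}$$
Indeed, the left side vanishes if $X<\max(2,z)$. Otherwise use the sieve bound $O(X/\log 2z)$ when $y\ge\sqrt X$, and Theorem B when $y<\sqrt X$.

Next, for $K,Z\ge2$, $0<Y\le Z$ and $v\ge1$,
$$\sum_{\substack{n>1,\ Y\le n\le KY\\ P^-(n)>v,\ F(n)\le Z}}\frac1n\ \ll\ \frac{\log K\,\log(2Z/Y)}{\log Z\,\log 2v}.\tag{2}$$
To see this, cover the range of summation by $O(\log K)$ intervals $(X/2,X]$ with $Y\le X\le Z$, and apply (1) with $y=Z/X$.

## 3. Proof of Theorem 1

Let $G_x$ be either of the two graphs on the integers $\le x$, and let $h(x)$ be $f(x)$ or $g(x)$ accordingly. In both cases:

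- $G_x$ contains the divisor graph on $[1,x]$;
- adjacent vertices $m,n$ satisfy $[m,n]\le x$;
- $rm$ and $rn$ are adjacent in $G_x$ if and only if $m$ and $n$ are adjacent in $G_{x/r}$.

Let $L$ be large, and put
$$\ell=\log L,\quad H=L^{10},\quad U=\ell^2,\quad w=\exp(L^{2/3}),\quad z=w^{2U},\quad T=z^U,\quad \eta=\ell^8L^{-2/3}.$$
Throughout this section $L/2\le\log x\le 2L$, and implied constants are absolute. The parameters depend only on $L$, so they stay fixed as $x$ varies in this range.

Let $W(t)$ be the largest total number of vertices in a family of disjoint paths of $G_t$ such that all vertices are $z$-smooth, each path has at least two vertices, and all ends lie in $\mathcal A(t/H)$. The empty family is allowed. Then $W$ is a nondecreasing, right-continuous, integer-valued function. It satisfies $W(t)\le t$, and $W(t)=0$ for $t<H$. Define
$$S(x)=\sum_{\substack{P^-(r)>z\\ F(r)\le x/H}}W\big(\min(x/r,T)\big).$$
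We shall show that $h(x)$ is close to $S(x)$.

### 3.1. Joining paths

Put $x'=(1+L^{-2})x$.

**Lemma 4.** *Let $\mathcal P$ be a family of disjoint paths in $G_x$, each with at least two vertices and with both ends in $\mathcal A(x/H)$. Then $h(x')$ is at least the total number of vertices of $\mathcal P$.*

*Proof.* We first free two primes. Let $q_1=p_s$ and $q_2=p_{s+1}$ be the two largest primes $\le H/2$. Define a completely multiplicative map $\sigma$ by
$$\sigma(p_i)=p_i\quad(i<s),\qquad \sigma(p_i)=p_{i+2}\quad(i\ge s).$$
It is injective, it preserves divisibility and least common multiples, and none of its values is divisible by $q_1$ or $q_2$.

By Ingham's theorem [I], $p_{i+1}-p_i\ll p_i^{2/3}$. Hence $\sigma(p)/p\le1+O(H^{-1/3})$ for every prime $p$. An integer $n\le x$ has $O(L)$ prime factors, counted with multiplicity, so
$$\sigma(n)\le(1+L^{-2})n .$$
Thus $\sigma(\mathcal P)$ is a family of disjoint paths in $G_{x'}$.

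By Theorem A there is a divisor path $\Gamma_0$ in $[1,2x/H]$ containing $\mathcal A(x/H)$. Put $\Gamma=\sigma(\Gamma_0)$. Every end of $\sigma(\mathcal P)$ lies on $\Gamma$. Call the paths $q_1\Gamma$ and $q_2\Gamma$ *lanes*. They lie in $G_{x'}$, and they are disjoint from each other and from $\sigma(\mathcal P)$.

Process the ends of $\sigma(\mathcal P)$ in their order along $\Gamma$, merging paths as follows. At any time at most two processed ends are *waiting*, and they hold different lanes. Suppose we reach the end $v$.

- If some waiting end $u$ belongs to a different current path from $v$, let $q\Gamma$ be its lane. Join the two paths by $u,qu,\dots,qv,v$, following that lane. Then $u$ stops waiting and the lane is released.
- Otherwise every waiting end is the other end of the current path of $v$, so at most one end is waiting. Give $v$ a free lane and let it wait.

A released lane is next used from a strictly later position on $\Gamma$, so the lane segments used are disjoint. No cycle is created. At the finish every remaining end is waiting, so at most one path remains. It contains all vertices of $\sigma(\mathcal P)$. ∎

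For each $r$ in the sum defining $S(x)$, take a family attaining $W(x/r)$ and multiply it by $r$. Different values of $r$ give disjoint families, since $r$ is the $z$-rough part of every vertex. Each end $rm$ satisfies $F(rm)=\max(F(r),rF(m))\le x/H$. Lemma 4 therefore gives
$$h(x')\ge S(x).\tag{3}$$

### 3.2. Cutting a path

As in Saias's upper bound [S1], we cut a path at the elements of a Schinzel–Szekeres set. Here we must use $\mathcal A(x/H)$ in place of $\mathcal A(x)$, and the task is to show that this smaller set still cuts most of the path into short pieces. We begin by discarding three small sets of vertices.

**Lemma 5.** *A path in $G_x$ has $O(x/L^2)$ vertices $n$ with $F(n)>xH$.*

*Proof.* Such a vertex $n$ has a divisor $b>1$ with $bP^-(b)>xH$. Let $M$ be the power of $2$ with $M\le x/b<2M$. Then $b\ge P^-(b)>HM$, and so $M\le\sqrt x$.

There are fewer than $2M$ multiples of $b$ up to $x$. Following the path forward from $n$, within $2M$ steps we therefore reach either its last vertex or an edge $uv$ with $b\mid u$ and $b\nmid v$. In the second case $[u,v]/v$ is divisible by a prime factor of $b$, whence $v<x/(HM)$.

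So each $M$ accounts for $O(M+x/H)$ vertices $n$. Summing over $M$ gives $O(\sqrt x+xL/H)$. ∎

**Lemma 6.** *For $y\in\{w,z\}$, there are $O(x/L^2)$ integers $n\le x$ whose $y$-rough part is less than $x/y^U$.*

*Proof.* Either $n\le xy^{-U/2}$, or $n$ has a $y$-smooth divisor exceeding $y^{U/2}$. By Rankin's method, the number of $n$ of the second kind is at most
$$xe^{-U/2}\prod_{p\le y}\big(1-p^{-1+1/\log y}\big)^{-1}\ll xe^{-U/2}\log y\ll x/L^2.\qquad∎$$

Call a $w$-rough integer $r\le x$ *regular* if it satisfies all of the following:

- **(R1)** $x/r\le w^U$;
- **(R2)** $P^-(r)>wH$;
- **(R3)** $F(r)\le x/H$;
- **(R4)** no integer $k\ge1$ satisfies $(w/H)^k\le x/r\le Hw^k$.

**Lemma 7.** *There are $O(\eta x/L)$ integers $n\le x$ with $F(n)\le xH$ whose $w$-rough part is not regular.*

*Proof.* Write $n=rm$, where $r$ is the $w$-rough part. By Lemma 6 we may assume (R1), so $r>1$. Put $t=x/r$. From $F(n)\le xH$ we get $F(r)\le xH$, $t>w/H$ and $F(m)\le tH$. By (1), each $r$ gives $O(t\ell/\log w)$ values of $m$.

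It therefore suffices to prove
$$\sum\frac1r\ll\frac{\ell^7}{L},\tag{4}$$
where $r$ runs over the $w$-rough integers in $[x/w^U,x]$ that satisfy $F(r)\le xH$ and fail one of (R2)–(R4).

*Failure of (R2).* Here $r=pr'$ with $w<p\le wH$ and $1<x/(Hw^{U+1})\le r'\le x$. Mertens' theorem gives $\sum1/p\ll\ell/\log w$, and (2) gives $\sum1/r'\ll U^2(\log w)/L$. The contribution is $O(\ell^5/L)$.

*Failure of (R3).* There is a splitting $r=dpe$ with $p>w$ and $x/H<dp^2\le xH$. The integer $e$ is $w$-rough and satisfies
$$p/(Hw^U)\le e\le pH,\qquad F(e)\le xH/(dp)\le pH^2.$$
For fixed $p$, (2) gives
$$\sum\frac1e\ll \frac{U^2\log w}{\log p}.$$
This bound also covers the term $e=1$, which can occur only if $p\le Hw^U$.

For $d>1$, apply (2) with $Y=x/(Hp^2)$, $K=H^2$, $Z=xH$ and $v=p-1$. It gives $\sum 1/d\ll\ell/L$. These terms contribute
$$\ll\frac{\ell U^2\log w}{L}\sum_{p>w}\frac1{p\log p}\ll\frac{\ell^5}L.$$
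If $d=1$, then $\sqrt{x/H}<p\le\sqrt{xH}$, so $\sum1/p\ll\ell/L$. The contribution is again $O(\ell^5/L)$.

*Failure of (R4).* By (R1), only $k\le2U$ can occur. For each such $k$, the integer $r$ lies in an interval $[Y,H^{k+1}Y]$ with $x/w^U\le Y\le x$. By (2), this interval contributes $O(U^2\ell/L)$. The total is $O(U^3\ell/L)=O(\ell^7/L)$.

This proves (4). ∎

Call the elements of $\mathcal A(x/H)$ *anchors*. The next lemma shows that a regular rough part cannot change along a path without passing through an anchor.

**Lemma 8.** *Suppose that $n\le x$ is not an anchor and that its $w$-rough part $r$ is regular. Then $n>x/w$, and every neighbour of $n$ in $G_x$ either has $w$-rough part $r$ or is an anchor.*

*Proof.* Write $n=rm$. By (R3) we have $rF(m)>x/H$ and $m>1$. So some divisor $b>1$ of $m$ satisfies $rbP^-(b)>x/H$.

Suppose that $n\le x/w$. Then $rb\le x/w$, so all prime factors of $b$ lie in $(w/H,w]$. If there are $k-1$ of them, counted with multiplicity, then
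$$(w/H)^k\le bw\le x/r<HbP^-(b)\le Hw^k.$$
This contradicts (R4). Hence $n>x/w$.

Let $n'$ be a neighbour of $n$, and put $N=[n,n']\le x$. Since $N/n<w$, the $w$-rough part of $N$ is $r$. Thus $n'=r'm'$, where $r'\mid r$ and $m'$ is $w$-smooth. If $r'\ne r$, then (R2) gives $N/n'>wH$, so
$$r'F(m')\le n'w<x/H.$$
Also $F(r')\le F(r)\le x/H$. Hence $n'$ is an anchor. ∎

**Proposition 9.** *We have $h(x)\le S(x)+O(\eta x/L)$.*

*Proof.* Let $\mathcal C$ be a path in $G_x$. Deleting its anchors, of which there are at most $x/H$, leaves subpaths that we call *pieces*. Call a piece regular if one of its vertices has a regular $w$-rough part $r$. By Lemma 8, all its vertices then have $w$-rough part $r$ and exceed $x/w$. By (R1), the piece has at most $w^U=\sqrt z$ vertices.

By Lemmas 5 and 7, the regular pieces contain all but $O(\eta x/L)$ vertices of $\mathcal C$.

Discard the regular pieces that contain an end of $\mathcal C$ or are adjacent on $\mathcal C$ to an anchor $\le x/z$. There are at most $2+2x/z$ of these, so we lose $O(x/L^2)$ vertices.

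To each remaining regular piece, add its two neighbouring anchors on $\mathcal C$ and the edges leading to them. The union is a subgraph of $\mathcal C$. It is therefore a family $\mathcal P$ of disjoint paths. Each has at least three vertices, and its ends are anchors.

Every vertex of $\mathcal P$ exceeds $x/z$. Two adjacent vertices exceeding $x/z$ have the same $z$-rough part, namely that of their least common multiple. So the $z$-rough part $\rho$ is constant on each path of $\mathcal P$. An end $\rho m$ is an anchor, and hence
$$F(\rho)\le x/H,\qquad F(m)\le (x/\rho)/H .$$
Dividing the paths with a given $\rho$ by $\rho$, we see that together they have at most $W(x/\rho)$ vertices.

By Lemma 6, the paths with $x/\rho>T$ have $O(x/L^2)$ vertices in total. The others have at most $S(x)$. ∎

### 3.3. Convergence

Let $t_1,\dots,t_J\in[H,T]$ be the points up to $T$ at which $W$ jumps, each repeated according to the size of the jump. Then $J=W(T)\le T$, and
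$$S(x)=\sum_{j=1}^JA(x/t_j,\ t_j/H,\ z).$$
Since $\log T=2\ell^4L^{2/3}$, Theorem B applies to every term with relative error $O(\eta)$. Also $\log(x/H)=(1+O(\eta))\log x$. All the main terms are positive, so
$$S(x)=\kappa_L\frac{x}{\log x}\big(1+O(\eta)\big)+O(T\sqrt x),\qquad \kappa_L=\sum_{j=1}^J\frac{a_{t_j/H,\,z}}{t_j}.\tag{5}$$
The number $\kappa_L\ge 0$ does not depend on $x$.

Put $\phi(x)=h(x)\log x/x$. Apply (3) at $x/(1+L^{-2})$ and Proposition 9 at $x$. With (5), they give
$$1+\phi(x)=(1+\kappa_L)\big(1+O(\eta)\big)\qquad(L\le\log x\le2L).$$
Thus $\psi(L)=\log(1+\phi(e^L))$ satisfies
$$|\psi(L')-\psi(L)|\ll(\log L)^8L^{-2/3}\tag{6}$$
for $L\le L'\le2L$. Summing over $L,2L,4L,\dots$ extends (6) to all $L'\ge L$.

Hence $\psi$ has a finite limit, which it approaches at the rate (6). The same is then true of $\phi$. The limit of $\phi$ is positive by Theorems A and B. This proves Theorem 1. ∎

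## 4. Proof of Theorem 2

All paths in this section are in the divisor graph. Following [EFH, T, S2], we group integers by their largest prime factor. We construct cycles, which will let us choose the ends of our paths freely.

Let $N(X,k)$ be the number of $p_k$-smooth $n$ with $F(n)\le2X$. If $X\ge p_k^2/2$, then
$$N(X,k)=1+\sum_{i\le k}N(X/p_i,i).\tag{7}$$
The values of $N(X,k)$ for $X<36$ can be read from the following complete list of the integers with $F(n)<72$.

| $n$ | 1 | 2 | 4 | 3 | 6 | 8 | 12 | 5 | 10 | 9 | 16 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $F(n)/2$ | 0.5 | 2 | 4 | 4.5 | 6 | 8 | 12 | 12.5 | 12.5 | 13.5 | 16 |

| $n$ | 18 | 20 | 15 | 24 | 7 | 14 | 28 | 30 | 21 | 32 |
|---|---|---|---|---|---|---|---|---|---|---|
| $F(n)/2$ | 18 | 20 | 22.5 | 24 | 24.5 | 24.5 | 28 | 30 | 31.5 | 32 |

**Lemma 10.** *If $k\ge5$, $i<j$ and $i+j=k+1$, then $4p_ip_j\le p_k^2$.*

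*Proof.* For $k\le56$ this is a direct check with the primes up to $263$. Let $k\ge57$. We may assume $4p_i>p_k\ge269$, so that $i\ge20$.

Put $u(t)=t(\log t+\log\log t-\frac12)$ and $\lambda=\log k+\log\log k$. We have $p_n<u(n)$ for $n\ge20$ by [RS], and $p_k>k(\lambda-1)$ by [D]. Since $\log u$ is concave on $[20,\infty)$,
$$2\sqrt{p_ip_j}\le2u\big(\tfrac{k+1}2\big)\le(k+1)(\lambda-1.17)\le k(\lambda-1)<p_k.\qquad∎$$

An *$(X,k)$-path* is a path of $p_k$-smooth integers $\le X$ with at least $N(X,k)$ vertices. Call $(X,k)$ *good* if there is a set $D\supseteq\{1,2\}$ such that any two distinct elements of $D$ are the ends of an $(X,k)$-path with vertex set $D$. We need two observations.

**(a)** *Suppose a cycle of $p_k$-smooth integers in $[2,X]$ passes through $2$ and has at least $N(X,k)-1$ vertices. Then $(X,k)$ is good.*

Let $D$ consist of the cycle and $1$. Paths with $1$ as an end are obvious. If the cycle is $v_1,\dots,v_s$, then $v_1$ is joined to $v_m$ by $v_1,\dots,v_{m-1},1,v_s,\dots,v_m$.

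**(b)** *If $(X,k)$ is good, then any distinct $p_k$-smooth $u,v\le X$ with $v$ even are the ends of an $(X,k)$-path.*

Below, the dots stand for a path through all of $D$. If $v\in D$, use $u,\dots,v$ when $u\in D$, and $u,1,\dots,v$ otherwise. If $v\notin D$, use $u,\dots,1,v$ when $u\in D\setminus\{1\}$, use $1,\dots,2,v$ when $u=1$, and use $u,1,\dots,2,v$ when $u\notin D$.

Call $(X,k)$ *exceptional* if $k\ge2$ and $4.5\le X<15$, or if $k=2$ and $15\le X<18$. Theorem 2 follows from the next proposition by taking $k$ large.

**Proposition 11.** *Every non-exceptional pair $(X,k)$ with $X\ge2$ and $k\ge1$ is good.*

*Proof.* We use induction on $\lfloor X\rfloor$. If $p_k^2>2X$, then $N(X,k)=N(X,k-1)$, and $(X,k-1)$ is also non-exceptional. So we may assume $X\ge p_k^2/2$. For $k=1$, take $D$ to be the powers of $2$ in $[1,X]$. For $k\ge2$ we construct a cycle as in (a).

*Initial cases.* In the following cycles, a bracketed entry is included exactly when the resulting vertex is within the permitted size.

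- For $k=3$, $15\le X<18$: $\;2,10,5,15,3,6,12,4,8,[16]$.
- For $k=3$, $18\le X<36$: $\;2,10,[20],5,[30],15,3,9,18,6,12,[24],4,8,16,[32]$.
- For $k=4$, $24.5\le X<30$: $\;2,14,[28],7,21,3,15,5,10,20,4,16,8,24,12,6,18$.
- For $k=4$, $30\le X<36$: $\;2,14,28,7,21,3,9,18,6,30,15,5,10,20,4,12,24,8,16,[32]$.
- For $k=5$, $60.5\le X<75$:
$$\begin{gathered}2,\quad 5\cdot(10,5,1,9,3,6,12,2,4,8),\quad 8,16,32,[64],4,\quad 11\cdot(4,2,1,[6],3),\\ 3\cdot(1,9,18,3,6,12,[24],4,8,16,2),\quad 7\cdot(6,3,1,4,8,2).\end{gathered}$$

The list of values of $F$, together with (7) in the last case, shows that these cycles are long enough.

*The general case.* The remaining ranges are $k=2$ with $X\ge18$; $k\in\{3,4\}$ with $X\ge36$; $k=5$ with $X\ge75$; and $k\ge6$. In all of them,
$$2p_ip_j\le X\qquad(i<j,\ i+j=k+1).\tag{8}$$
This is immediate for $k\le4$ and follows from Lemma 10 for $k\ge5$.

Call an index $i$ *low* if $2i\le k+1$, and *high* otherwise. For each $i\le k$ we shall find an $(X/p_i,i)$-path $Q_i$ with the following ends.

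- If $i$ is low, $Q_i$ runs from $1$ to $2$.
- If $j$ is high and $i=k+1-j$, then $Q_j$ starts at a multiple of $2p_i$. It ends at a multiple of $p_{i+1}$ if $j>i+1$, and at a multiple of $2$ if $j=i+1$.

Given these paths, concatenate all $k$ blocks in the order
$$p_1Q_1,\ p_kQ_k,\ p_2Q_2,\ p_{k-1}Q_{k-1},\ \dots$$
The blocks are disjoint, since every element of $p_iQ_i$ has largest prime factor $p_i$. The conditions on the ends make consecutive blocks adjacent. The first vertex is $2$ and the last is even, so we obtain a cycle. By (7) it is long enough.

It remains to find the paths. If $(X/p_i,i)$ is not exceptional, then $Q_i$ exists by the induction hypothesis and (b). For high indices we use (8) and Bertrand's postulate here, to see that the required ends are small enough.

Let $i$ be low, and put $M=X/p_i$. If $i=3$, then $X\ge75$, so $M\ge15$. If $i\ge4$, then $M\ge p_{2i-1}^2/(2p_i)>15$. So the only exceptional case is $i=2$ with $12\le M<18$. In that case take
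$$Q_2=(1,9,3,6,12,4,8,[16],2).$$

Finally, let $j$ be high, and suppose $(M,j)$ is exceptional, where $M=X/p_j$. Put $q=p_{k+1-j}$, and let $q^+$ be the next prime. By (8) we have $M\ge2q$, so $q\le7$. Take $Q_j$ from this table.

| Ends divisible by | $M<12$ | $M\ge12$ |
|---|---|---|
| $4,\ 2$ | $4,[8],1,3,6,2$ | $4,8,[16],1,9,3,6,12,2$ |
| $4,\ 3$ | $4,[8],2,1,[6],3$ | $4,8,2,10,5,1,12,6,3,9$ |
| $6,\ 2$ | $6,3,1,4,[8],2$ | $12,6,3,9,1,5,10,2,4,8$ |
| $6,\ 5$ | $6,2,4,[8],1,5$ | $12,6,3,9,1,4,8,2,10,5$ |
| $2q,\ 2\ \ (q\ge5)$ | $10,5,1,4,8,2$ | $2q,q,1,9,3,6,12,4,8,2$ |
| $2q,\ q^+\ \ (q\ge5)$ | $10,2,4,8,1,7$ | $2q,2,8,4,12,6,3,9,1,q^+$ |

The first row occurs only for $j=k=2$. There $6\le M<18$, and the path contains every integer counted by $N(M,2)$. In the other rows $j\ge3$ and $M<15$. On the intervals $[4.5,6)$, $[6,8)$, $[8,12)$ and $[12,15)$ we have $N(M,j)\le4,5,6,10$ respectively. So all these paths are long enough. ∎

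## 5. Proof of Theorem 3

We shall construct pairwise disjoint divisor paths $\Gamma_j$, each with $\gg2^j/j$ vertices of size $O(2^j)$. To make them disjoint, we multiply each vertex $n$ by a reserved prime that records $\log(2^j/n)$. This prime is small when $n$ is close to $2^j$, and so we lose only a constant factor.

Call the primes $\tau_s=p_{(s+2)^2}$, for $s\ge0$, *tags*. They satisfy
$$\tau_s\ll(s+2)^3,\qquad \sum_s\frac{\log\tau_s}{\tau_s}<\infty.$$
Let $\mathcal T_x$ be the set of integers $n$ that are not divisible by $2$, by $3$ or by any tag, and for which every splitting $n=dpe$ satisfies
$$dp^2(\log p)^6\le x.\tag{9}$$

**Lemma 12.** *For large $x$ we have $|\mathcal T_x|\gg x/\log x$.*

*Proof.* Let $z$ now be a large constant, and let $x$ be large in terms of $z$. The implied constants below do not depend on $z$. Put $\Delta=x/(z^2\log x)$.

Let $\mathcal N$ be the set of $z$-rough $n\le x/z^2$ with $F(n)\le x$. By Theorem B, $|\mathcal N|\gg\Delta$. We bound $|\mathcal N\setminus\mathcal T_x|$.

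A tag $\tau$ dividing some $n\in\mathcal N$ satisfies $z<\tau\le\sqrt x$. Applying (1) to $n/\tau$, we find that the number of elements of $\mathcal N$ divisible by a tag is
$$\ll\sum_{z<\tau\le\sqrt x}\Big(1+\frac{\Delta\log\tau}{\tau\log z}\Big)\ll\frac{\Delta}{\log z}.$$

Every other element of $\mathcal N\setminus\mathcal T_x$ has a splitting $n=dpe$ with $x/(\log p)^6<dp^2\le x$.

If $e=1$, then $z^2\le x/n<p(\log p)^6$. So $n$ is $z_1$-rough, where $z_1=z^2/(2\log z)^6$. By Theorem B, the number of these $n$ is at most
$$A(x/z^2,z^2,z_1)\ll\Delta\frac{\log\log z}{\log z}.$$

Now let $e>1$. Then $e$ is $z$-rough, $e\le x/(z^2dp)$, and $F(e)\le x/(dp)$. Since $x/(dp)\ge p$, (1) gives $O(x/(z^2dp\log p))$ choices of $e$. For fixed $p$, (2) with $K=(\log p)^6$, $Z=x$ and $v=p-1$ gives
$$\sum_{d>1}\frac1d\ll\frac{\log\log p}{\log x}.$$
So the terms with $d>1$ contribute
$$\ll\Delta\sum_{p>z}\frac{\log\log p}{p\log p}\ll\Delta\frac{\log\log z}{\log z}.$$
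If $d=1$, then $\sqrt x/(\log x)^3<p\le\sqrt x$, and the contribution is $O(\Delta\log\log x/\log x)$.

For a sufficiently large fixed $z$, at least half of $\mathcal N$ therefore lies in $\mathcal T_x$. ∎

**Disjoint lists.** Let $x=2^j$ with $j\ge j_0$, where $j_0$ is large. The set $\mathcal T_x\subset[1,x]$ is a tree with root $1$, in which the parent of a node $n>1$ is $n/P^-(n)$. For $n\in\mathcal T_x$ put
$$n^*=n\,\tau_{\,j-\lceil\log_2n\rceil},$$
where $\log_2$ is the logarithm to base $2$. The integer $n^*$ determines $n$ and its tag, and hence also $j$.

Traverse the tree depth first. Write down $n^*$ on first entering the node $n$, and $2n^*$ on finally leaving it. This gives a list of $2|\mathcal T_x|$ distinct integers, running from $\tau_j$ to $2\tau_j$. Lists belonging to different $j$ are disjoint.

We claim that consecutive entries $u,u'$ satisfy $[u,u']\ll x$. Their two nodes are either the same leaf, or a parent and its child, or siblings. In each case write the larger node as $dp$, where $d$ is its parent. Both nodes are multiples of $d$, and their least common multiple is at most $dp^2$. Both tags are $O(\log^3(x/d))$.

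Put $Y=x/(dp^2)$. By (9), $Y\ge(\log p)^6\ge1$. Hence
$$[u,u']\ll dp^2\log^6(x/d)=dp^2(\log Y+2\log p)^6\ll dp^2Y=x,$$
as claimed.

**From lists to paths.** A given integer $N$ equals $[u,u']$ for at most $16$ consecutive pairs, over all the lists together. Indeed, removing the tags and any factor $2$ from $N$ leaves the least common multiple $m$ of the two nodes. The larger node is $m$ or $m/P^-(m)$. Its entry is obtained by multiplying it by one of at most two tags, and by $1$ or $2$. So there are at most eight possibilities for this entry, and each entry belongs to at most two consecutive pairs.

Between each consecutive pair $u,u'$ insert $3^i[u,u']$ with $1\le i\le16$, using different $i$ for pairs with the same least common multiple. No original entry is divisible by $3$, so all the resulting integers are distinct.

We obtain pairwise disjoint divisor paths $\Gamma_j$ for $j\ge j_0$. The path $\Gamma_j$ runs from $\tau_j$ to $2\tau_j$ and has $\gg2^j/j$ vertices. All of them are $O(2^j)$, and none is divisible by $4$.

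**The permutation.** As in [MS], we insert the missing integers one at a time. Write down $\Gamma_{j_0},\Gamma_{j_0+1},\dots$ in order, and place three integers $b_j,m_j,b_j'$ between $\Gamma_j$ and $\Gamma_{j+1}$:

- $m_j$ is the least positive integer that lies in no $\Gamma_i$ and has not been placed earlier;
- $b_j$ and $b'_j$ are the two least positive multiples of $4m_j\tau_j\tau_{j+1}$ that have not been placed earlier.

Multiples of $4$ lie in no $\Gamma_i$, and only $O(j)$ integers have been placed earlier. So $m_j\ll j$ and $b_j,b_j'\ll j^8$.

The resulting sequence $(a_n)$ is a divisor path that contains every positive integer exactly once. Suppose $a_n$ lies in $\Gamma_j\cup\{b_j,m_j,b'_j\}$ with $j>j_0$. Then $n\ge|\Gamma_{j-1}|\gg2^j/j$, and so
$$a_n\ll2^j\ll n\log 2n.$$
Since $[a_n,a_{n+1}]=\max(a_n,a_{n+1})$, Theorem 3 follows. ∎

## References

[CJ] Y.-G. Chen and C.-S. Ji, *The permutation of integers with small least common multiple of two subsequent terms*, Acta Math. Hungar. 132 (2011), 307–309.

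[D] P. Dusart, *The $k$th prime is greater than $k(\ln k+\ln\ln k-1)$ for $k\ge2$*, Math. Comp. 68 (1999), 411–415.

[EFH] P. Erdős, R. Freud and N. Hegyvári, *Arithmetical properties of permutations of integers*, Acta Math. Hungar. 41 (1983), 169–176.

[I] A. E. Ingham, *On the difference between consecutive primes*, Quart. J. Math. 8 (1937), 255–266.

[MS] P. Mazet and E. Saias, *Étude du graphe divisoriel 4*, Ann. Fac. Sci. Toulouse Math. 29 (2020), 971–975.

[Pol] A. D. Pollington, *There is a long path in the divisor graph*, Ars Combin. 16-B (1983), 303–304.

[Pom] C. Pomerance, *On the longest simple path in the divisor graph*, Congr. Numer. 40 (1983), 291–304.

[RS] J. B. Rosser and L. Schoenfeld, *Approximate formulas for some functions of prime numbers*, Illinois J. Math. 6 (1962), 64–94.

[S1] E. Saias, *Applications des entiers à diviseurs denses*, Acta Arith. 83 (1998), 225–240.

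[S2] E. Saias, *Étude du graphe divisoriel 5*, J. Théor. Nombres Bordeaux 36 (2024), 175–214. Statements are quoted from the July 2021 version, arXiv:2107.03855.

[T] G. Tenenbaum, *Sur un problème de crible et ses applications, 2. Corrigendum et étude du graphe divisoriel*, Ann. Sci. École Norm. Sup. (4) 28 (1995), 115–127.

[W] A. Weingartner, *The Schinzel–Szekeres function*, arXiv:2310.13038.
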